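\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\cu}{\operatorname{curl}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\allowdisplaybreaks

\title{A sharp Faber--Krahn inequality for the $curl\,curl$ operator on convex electromagnetic cavities via the harmonic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:} We prove that the first eigenvalue of the $curl\,curl$ operator on a perfectly conducting bounded convex cavity $\Omega\subset\R^3$ satisfies $\lambda_1(\Omega)|\partial\Omega|>2\pi j^2$, where $j$ is the first positive zero of the Bessel function $J_0$. The constant is optimal, and minimizing sequences of given surface area collapse onto a flat disc. This proves a conjecture of Henrot, Mazari-Fouquer, Privat and Stantejsky. We show that the deficit in the inequality decreases when the wall of the cavity moves by harmonic mean curvature. The key step is a nonlinear Gaffney-type inequality for Maxwell eigenfields, with weights depending on the ratio of the electric and magnetic intensities.

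\section{Introduction}

The subject of this paper is the lowest resonant frequency of an electromagnetic cavity and its dependence on the shape of the wall. The cavity is a bounded Lipschitz domain $\Omega\subset\R^3$ with outer unit normal $\nu$. If the wall is a perfect conductor and the material constants equal one, a standing wave of angular frequency $\sqrt\lambda$ is described by real vector fields $E,H$ such that
\begin{equation}\label{maxwell}
\cu E=\sqrt\lambda\,H,\quad \cu H=\sqrt\lambda\,E\ \ \text{in }\Omega,\qquad
\nu\times E=0,\quad \nu\cdot H=0\ \ \text{on }\partial\Omega .
\end{equation}
Eliminating $H$ leads to the eigenvalue problem
\begin{equation}\label{main}
\begin{cases}
\cu\cu E=\lambda E,\quad \di E=0,&\text{in }\Omega,\\
\nu\times E=0,&\text{on }\partial\Omega,
\end{cases}
\end{equation}
whose first positive eigenvalue we denote by $\lambda_1(\Omega)$.

Much is known about small changes of $\Omega$. Hadamard-type formulas were proved in \cite{jimbo,lz1}. Lamberti and Zaccaron \cite{lz2} obtained spectral stability under weak assumptions on the perturbation, by means of Piola transforms and uniform Gaffney inequalities. The basic global question is whether the Faber--Krahn inequality has an electromagnetic counterpart.

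For general cavities it does not. Krej\v{c}i\v{r}\'{\i}k, Lamberti and Zaccaron \cite{klz} showed that $\lambda_1$ can be arbitrarily small when either the volume or the surface area $|\partial\Omega|$ is prescribed; see also \cite{fp}. For the volume this happens even among cuboids. For the surface area their counterexamples are not convex. They found that the infimum of $\lambda_1(\Omega)|\partial\Omega|$ among cuboids is $4\pi^2$, which is less than the value for a ball, and they proposed to study this product under geometric constraints.

For convex cavities, $\lambda_1$ is at least the first positive Neumann eigenvalue \cite{gs,pauly}, so that the Payne--Weinberger inequality \cite{pw} gives
\begin{equation}\label{pw}
\lambda_1(\Omega)\ge \pi^2/(\operatorname{diam}\Omega)^2 .
\end{equation}
Savo \cite{savo} determined $\lambda_1$ up to universal factors in terms of the John ellipsoid. Recently Henrot, Mazari-Fouquer, Privat and Stantejsky \cite{hmps} proved that $\lambda_1(\Omega)|\partial\Omega|$ has a positive infimum among convex cavities. They solved the problem for right cylinders, and they excluded minimizers of class $C^3$ with positive principal curvatures. In \cite[Conjecture~1.6]{hmps} they conjectured that the infimum is $2\pi j^2$, where $j=2.4048\ldots$ is the first positive zero of $J_0$, that it is not attained, and that minimizing sequences collapse onto a plane.

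Our aim is to prove this conjecture. We show that
\begin{equation}\label{fk}
\lambda_1(\Omega)\,|\partial\Omega|>2\pi j^2
\end{equation}
for every bounded convex domain $\Omega\subset\R^3$, with no smoothness assumption. We also show that the constant is approached only by cavities which, after rescaling, converge to a flat disc.

We do not use symmetrization. We let $\partial\Omega$ move inwards with speed
\[
\kappa=\frac{\kappa_1\kappa_2}{\kappa_1+\kappa_2},
\]
where $\kappa_1,\kappa_2$ are the principal curvatures. By a theorem of Andrews \cite{andrews} the cavity shrinks to a point, and it is well known that its surface area decreases at the constant rate $4\pi$. In view of the Hadamard formula, the non-strict form of \eqref{fk} then follows from the estimate
\begin{equation}\label{key}
\int_{\partial\Omega}\bigl(|H|^2-|E|^2\bigr)\,\kappa\,dS\le\frac{2\lambda}{j^2}\int_\Omega|H|^2\,dx ,
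\end{equation}
which we prove for all solutions of \eqref{maxwell} in smooth cavities with positive principal curvatures. The idea of deriving an isoperimetric inequality from a contracting flow is borrowed from Topping \cite{topping} and Schulze \cite{schulze}.

The classical proof of the Gaffney inequality applies the divergence theorem to $(H\cdot\nabla)H$. It gives \eqref{key} with $1/2$ in place of $2/j^2$. To reach the sharp constant we define a function $r$ by $J_0(r)/J_1(r)=|E|/|H|$, and we construct a vector field whose coefficients depend on $r$ and on the angle between $E$ and $H$. For the fundamental mode of a flat circular cylinder, $r$ is a multiple of the distance from the axis. It thus resembles the pseudo-radial functions used for scalar overdetermined problems in \cite{abm}.

The plan of the paper is the following. Section~2 collects notation and known facts, and introduces some explicit functions of $r$. Section~3 contains the proof of \eqref{key}, see Theorem~\ref{gaffney}. In Section~4 we prove the monotonicity along the flow and our main result, Theorem~\ref{principal}. The inequalities in one variable on which Section~3 rests are proved in Section~5.

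\section{Preliminaries and notation}

\subsection{Classes of convex sets}

Let $\K$ be the class of non-empty bounded open convex subsets of $\R^3$. Let $\K_+$ consist of those with $C^\infty$ boundary and principal curvatures $0<\kappa_1\le\kappa_2$. Convergence of convex sets means Hausdorff convergence of their closures. The class $\K_+$ is dense in $\K$, and the surface area is continuous and strictly increasing with respect to inclusion, see \cite{schneider}. We need the following special case of the main result of \cite{andrews}.

\begin{theorem}[Andrews]\label{flow}
For every $\Omega\in\K_+$ there is a smooth family $\Omega_t\in\K_+$, $0\le t<t_*<\infty$, with $\Omega_0=\Omega$, whose boundary moves with velocity $-\kappa\nu$ and which converges to a point as $t\to t_*$.
\end{theorem}

By the Gauss--Bonnet theorem,
\begin{equation}\label{area}
\frac{d}{dt}|\partial\Omega_t|=-\int_{\partial\Omega_t}\kappa_1\kappa_2\,dS=-4\pi .
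\end{equation}
For a bounded convex planar domain $\Sigma$, let $\lambda^D(\Sigma)$ be the first eigenvalue of the Dirichlet Laplacian. It is continuous under convergence of convex domains, and $\lambda^D(\Sigma)|\Sigma|\ge\pi j^2$, with equality only for discs \cite{henrot}.

\subsection{Function spaces and Piola transforms}

Let $\Omega\in\K$, and let $\|\cdot\|$ denote the $L^2$-norm. The space $H_0(\cu,\Omega)$ consists of the fields in $L^2(\Omega)^3$ whose extension by zero has curl in $L^2(\R^3)^3$, see \cite[Lemma~1]{lz2}. The eigenvalue $\lambda_1(\Omega)$ is the minimum of $\|\cu E\|^2/\|E\|^2$ over the non-zero divergence-free fields in this space. For such fields the Gaffney inequality holds with a constant independent of $\Omega\in\K$, see \cite[Theorem~2.17]{abdg}:
\begin{equation}\label{unigaff}
\|\nabla E\|\le\|\cu E\| .
\end{equation}
A non-trivial solution $(E,H)$ of \eqref{maxwell} with $\lambda>0$ is called a \emph{mode}. It satisfies $\|E\|=\|H\|$, it is real analytic in $\Omega$, and it is smooth up to the boundary if $\Omega\in\K_+$, see \cite{weber}. A \emph{first mode} is a mode with $\lambda=\lambda_1(\Omega)$ and $\|E\|=1$.

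\begin{lemma}\label{piola}
Let $\Psi$ be an orientation preserving bi-Lipschitz map of $\Omega\in\K$ onto $\tilde\Omega\in\K$. For a field $F$ on $\Omega$ put $F^\Psi=(D\Psi\,F/\det D\Psi)\circ\Psi^{-1}$. If $(E,H)$ is a first mode of $\Omega$, then
\begin{equation}\label{piolaineq}
\lambda_1(\tilde\Omega)\le\lambda_1(\Omega)\,\|E^\Psi\|^2\,\|H^\Psi\|^2 .
\end{equation}
Moreover, if $\Omega_i\to\Omega$ in $\K$, then $\limsup\lambda_1(\Omega_i)\le\lambda_1(\Omega)$.
\end{lemma}

\begin{proof}
Let $\tilde E=(D\Psi^{-T}E)\circ\Psi^{-1}$. By the usual transformation rules \cite{bps}, we have $\tilde E\in H_0(\cu,\tilde\Omega)$, $\cu\tilde E=(\cu E)^\Psi$ and $\di E^\Psi=0$. The orthogonal projection $\Pi$ onto divergence-free fields subtracts the gradient of an $H^1_0$ function. Hence
\[
1=\int_{\tilde\Omega}\tilde E\cdot E^\Psi dx=\int_{\tilde\Omega}\Pi\tilde E\cdot E^\Psi dx
\le\lambda_1(\tilde\Omega)^{-1/2}\|\cu\tilde E\|\,\|E^\Psi\| ,
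\]
which is \eqref{piolaineq}. For the last claim assume $0\in\Omega$ and take $\Psi_i(x)=x\,|x|_\Omega/|x|_{\Omega_i}$, where $|\cdot|_\Omega$ is the Minkowski functional. These maps are uniformly bi-Lipschitz. Since the gradients of convergent convex functions converge almost everywhere, $D\Psi_i\to I$ almost everywhere. We conclude by dominated convergence.
\end{proof}

\subsection{Auxiliary functions}\label{aux}

All the quantities in this subsection are functions of $r\in\,]0,j]$. We set
\[
y=\frac{J_0(r)}{J_1(r)},\quad z=ry,\quad \eta=\frac yr,\quad \sigma=\frac{2-z}{r^2},\quad
\Phi=1-\sigma z,\quad \omega=\frac1{\Phi+\eta},\quad \theta=\eta\omega .
\]
The function $z$ decreases from $2$ to $0$, and $y$ decreases from $+\infty$ to $0$. With $\beta=1/(j^2+2)$, the weights in our vector field are
\[
\mu=\beta(r^2+2),\qquad k=2-z-\mu+\beta z,\qquad \phi=\Phi+2\eta k,\qquad \ell=1-z/2 .
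\]
We also abbreviate
\begin{gather*}
m=(1-\beta)\Phi-2\beta,\qquad f=1+\Phi(1-z-k)+zm,\qquad d_0=\eta k+zm,\\
d=\omega d_0,\qquad a=\mu-\beta z\omega,\qquad \chi=\tfrac12z\Phi\omega .
\end{gather*}
From $J_0'=-J_1$ and $J_1'=J_0-J_1/r$ we get
\begin{equation}\label{ode}
y'=-1/\omega,\qquad z'=-r\Phi,\qquad k'=rm,\qquad (r^2\phi)'=2rf .
\end{equation}
Directly from the definitions,
\begin{equation}\label{alg}
y^2=\eta z,\qquad 2\ell\eta=\sigma z=1-\Phi,\qquad \omega(f-d_0)=\mu-\beta z=2\ell-k .
\end{equation}
The divergence of our vector field will be expressed through the quadratic forms
\begin{align*}
B(p,q,g)&=p^2+aq^2+\phi g^2-(a-\beta z^2\theta)pq-(1-\theta f)pg-d\,qg,\\
T(w,\xi)&=\Phi w^2+2kw\xi+\mu\xi^2,\\
C(p,q)&=C_2p^2-C_1pq+C_0q^2,\\
D(u,c)&=D_2u^2+D_1uc+(1-D_0)c^2,
\end{align*}
where
\begin{align*}
D_2&=\phi-\tfrac14\Phi,& D_1&=\tfrac12k+zm+\phi\ell,& D_0&=\tfrac14(\Phi z^2+2kz+\mu),\\
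C_2&=D_2+\theta f,& C_1&=\omega f-\beta z\theta+\tfrac12k,& C_0&=a-\tfrac14\mu .
\end{align*}
Finally, let
\[
L_0=2\ell^2+\tfrac12z+\sigma z(1-z),\qquad L_1=\ell+\sigma z,\qquad L_2=\ell+\chi-\tfrac12z\Phi-\sigma z(1-z).
\]
The following lemma is proved in Section~5.

\begin{lemma}\label{scalar}
For every $r\in\,]0,j]$ the following statements hold.
\begin{enumerate}[label=(\roman*),font=\upshape]
\item We have $\frac14\le\sigma\le2/j^2$, $\sigma z\le\frac12$, $0.85\le\phi\le1$, $\frac14<a\le\mu\le1$, and
\begin{gather*}
\ell^2\le k\le\ell\le\min\{a,\Phi\},\qquad 0\le\chi\le2\ell,\qquad \eta^2(2\ell-\chi)\le\tfrac12,\\
L_2^2\le a,\qquad |a-\beta z^2\theta|\le a .
\end{gather*}
\item We have $d\ge0$ and $\bigl(|\frac12-\theta f|+\frac23d\bigr)^2<4\bigl(\frac7{10}-\frac a3\bigr)\bigl(\frac5{12}-\frac{d^2}{3a}\bigr)$.
\item Let $\delta=\min\{\frac14,\Phi-k^2/\mu\}$. The form $C(p,q)+\frac\delta4p^2$ is non-negative, and it is positive definite if $r<j$.
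\item The following forms are positive definite:
\begin{align*}
\tilde C(p,q)&=C(p,q)+\tfrac1{16}\bigl((\tfrac32\ell-\chi)q^2+\chi\eta\,pq\bigr)-\tfrac1{100}(z^2p^2+q^2),\\
\tilde D(u,c)&=D(u,c)+\tfrac1{16}(L_1uc+L_0c^2)-\tfrac1{256}c^2,\\
\hat D(u,c)&=D(u,c)+(\phi-\tfrac7{10})u^2-(\tfrac18-\tfrac z{25})c^2 .
\end{align*}
\item We have $r^2\phi+2\mu y^2+2z\sqrt{\mu\phi}\ge j^2(1-y^2)$.
\end{enumerate}
\end{lemma}

\section{A Gaffney-type inequality with Bessel weights}

Let $\Omega\in\K$ and let $(E,H)$ be a mode. After a dilation we may assume that $\lambda=1$, so that $\cu E=H$ and $\cu H=E$. By analyticity, $E$ and $H$ vanish only on a null set.

\begin{defn}\label{field}
At the points where $E\ne0$ and $H\ne0$ let
\[
n=\frac E{|E|},\qquad \tau=\frac H{|H|},\qquad b=\tau\times n,\qquad c=\tau\cdot n ,
\]
and define $r\in\,]0,j[$ by $y(r)=|E|/|H|$. Put
\[
U=-(H\cdot\nabla)H,\qquad V=-(E\cdot\nabla)E,\qquad Z=E\times\sum_{i=1}^3b_i\nabla H_i .
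\]
The \emph{Bessel--Gaffney field} of the mode is $W=W_0+\frac1{16}W_1$, where
\[
W_0=\tfrac12r^2\phi\,U+\tfrac12\mu\,V-rk\,Z,\qquad W_1=\ell c^2\,(V-H\times E).
\]
\end{defn}

We begin with the behaviour of $W$ on the wall.

\begin{lemma}\label{boundary}
If $\Omega\in\K_+$, then $W$ extends to a Lipschitz field on $\overline\Omega$, and
\[
W\cdot\nu\ge\tfrac12j^2\bigl(|H|^2-|E|^2\bigr)\kappa\qquad\text{on }\partial\Omega .
\]
\end{lemma}

\begin{proof}
The function $\arctan(J_1/J_0)$ is smooth on $[0,j]$ and has positive derivative. Hence $r,\phi,\mu,k,\ell$, regarded as functions of $(E,H)\in\R^6$, are bounded and have gradients $O((|E|+|H|)^{-1})$. Moreover $r$ and $\ell$ are $O(|H|/(|E|+|H|))$. It follows that the coefficients $r^2\phi H$, $\mu E$, $rk\,E\otimes b$ and $\ell c^2E$ have bounded gradients where $E\ne0$ and $H\ne0$. So they extend to Lipschitz functions on $\R^6$, and the last two vanish when $E=0$ or $H=0$. This proves the first claim.

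On $\partial\Omega$ the field $H$ is tangential and $E$ is normal. Therefore $Z$ and $W_1$ do not contribute to $W\cdot\nu$. Also $U\cdot\nu=H\cdot(H\cdot\nabla)\nu\ge\kappa_1|H|^2$, and $\di E=0$ gives $V\cdot\nu=(\kappa_1+\kappa_2)|E|^2$. Thus $W\cdot\nu\ge0$, which suffices where $H=0$. Elsewhere the Cauchy--Schwarz inequality gives
\[
\frac{2\,W\cdot\nu}{|H|^2}\ge(r^2\phi+\mu y^2)\kappa_1+\mu y^2\kappa_2
\ge\Bigl(\sqrt{r^2\phi+\mu y^2}+y\sqrt\mu\Bigr)^2\kappa ,
\]
with $r=j$ if $E=0$. The conclusion follows from Lemma~\ref{scalar}(v).
\end{proof}

We next compute $\di W$ at a point where $E\ne0$ and $H\ne0$. Since $W$ is homogeneous of degree two in $(E,H)$, we may assume that $|H|=1$ at this point. We choose positively oriented Cartesian axes such that, at the point,
\[
E=ye_3,\qquad H=se_2+ce_3,\qquad b=se_1,\qquad s^2+c^2=1 .
\]
We write $E_{il}=\partial_iE_l$ and $G_{il}=r\,\partial_iH_l$. By Maxwell's equations both matrices are trace-free, and
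\begin{equation}\label{jets}
\begin{gathered}
G_{12}-G_{21}=z,\qquad G_{13}=G_{31},\qquad G_{23}=G_{32},\\
E_{12}-E_{21}=c,\qquad E_{31}-E_{13}=s,\qquad E_{23}=E_{32}.
\end{gathered}
\end{equation}
We introduce vectors $p,q,h$ and scalars $u,w_i,\xi_i,g_i$ by
\begin{gather*}
p_i=sG_{2i}+cG_{3i}+s\delta_{i1},\qquad q_i=E_{3i},\qquad h=s(-G_{21}-1,\,G_{11},\,0),\\
u=sG_{31},\qquad w_1=c(G_{21}+\tfrac12z)-\tfrac12u,\qquad w_2=cG_{11}+\tfrac12p_3,\\
\xi_1=\tfrac12(E_{12}+E_{21}),\qquad \xi_2=\tfrac12(E_{11}-E_{22}),\qquad g_i=p_i+h_i\quad(i=1,2).
\end{gather*}
These variables are not independent. They satisfy
\begin{equation}\label{links}
cu=sg_1,\qquad \tfrac12sp_3=sw_2-ch_2,\qquad sw_1=-ch_1-\ell cs-\tfrac12su .
\end{equation}

\begin{lemma}\label{identity}
With the above notation,
\begin{equation}\label{master}
1-\di W_0=\sum_{i=1}^2\bigl(B(p_i,q_i,g_i)+T(w_i,\xi_i)\bigr)+C(p_3,q_3)+D(u,c).
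\end{equation}
\end{lemma}

\begin{proof}
By \eqref{jets} we have $\nabla|E|=q-se_1$, and $N:=r\nabla|H|=p+s(z-1)e_1$. Hence $\nabla y=q-\eta p-se_1/\omega$. Writing $v=\omega(q-\eta p)$ and using \eqref{ode}, we obtain
\begin{equation}\label{values}
\nabla r=se_1-v,\qquad rU=se_1-p,\qquad V=-yq,\qquad Z=\eta(h+se_1).
\end{equation}
Since $E$ and $H$ are divergence-free, $r^2\di U=-\sum G_{il}G_{li}$ and $\di V=-\sum E_{il}E_{li}$. In our variables these formulas read
\begin{align}
-\tfrac12r^2\di U&=\sum_{i=1}^2(p_i^2+p_ih_i+h_i^2+w_i^2)+\tfrac34(p_3^2+u^2)\notag\\
&\qquad-\ell cu+2\ell sh_1+(1-z)s^2-\tfrac14z^2c^2,\label{divU}\\
-\tfrac12\di V&=\sum_{i=1}^2(q_i^2+\xi_i^2)+\tfrac34q_3^2-sq_1-\tfrac14c^2 .\label{divV}
\end{align}

To treat $Z$, put $\rho_i=sG_{i3}-cG_{i2}$. Then $G_{i2}=sN_i-c\rho_i$, and
\begin{equation}\label{rho}
cG_{21}+\rho_1=u-cz,\qquad cG_{21}-\rho_1=2w_1,\qquad \rho_2=p_3+cG_{11},\qquad \rho_3=-g_2 .
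\end{equation}
The formula for the divergence of a cross product gives
\[
\di Z=b\cdot(H\cdot\nabla)H-y\,(\partial_1b\cdot\partial_2H-\partial_2b\cdot\partial_1H),
\]
where
\[
\partial_ib=\partial_iH\times e_3-s\,\partial_i|H|\,e_1-y^{-1}\bigl(cE_{i2}\,e_1+E_{i1}(se_3-ce_2)\bigr).
\]
Substituting, and then using \eqref{rho}, we find
\begin{align}
r\di Z&=s(p_1-s)+\eta\bigl(N\cdot(h+se_1)-2c(G_{11}\rho_2-G_{21}\rho_1)\bigr)\notag\\
&\qquad+c(E_{12}G_{21}-E_{22}G_{11})+E_{11}\rho_2-E_{21}\rho_1\notag\\
&=s(p_1-s)+\eta N\cdot(h+se_1)+2\sum_{i=1}^2w_i(\xi_i-\eta w_i)\notag\\
&\qquad-\tfrac12p_3(q_3-\eta p_3)+\tfrac12(u-cz)\bigl(c+\eta(u-cz)\bigr).\label{divZ}
\end{align}
By \eqref{ode} and \eqref{values},
\begin{align*}
\di W_0&=\tfrac12r^2\phi\di U+\tfrac12\mu\di V-kr\di Z\\
&\qquad+(v-se_1)\cdot\bigl(f(p-se_1)+\beta zq+d_0(h+se_1)\bigr).
\end{align*}

We insert \eqref{divU}, \eqref{divV} and \eqref{divZ}, and collect terms with the help of \eqref{alg}. The coefficients of $s^2$ and $sq_1$ are, respectively,
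\[
-(\phi-k\eta)(1-z)+k+f-d_0=1,\qquad \mu-\beta z-\omega(f-d_0)=0 .
\]
The coefficients of $sp_1$ and $sh_1$ are equal:
\[
\theta(f-d_0)-f-k(1+\eta)=-2\ell\phi+k\eta(1-z)-d_0 .
\]
Since $s(p_1+h_1)=cu$, these two terms join the other terms in $u$ and $c$, and the total is $-D_2u^2-D_1uc+D_0c^2$. The terms in $w_i,\xi_i$ give $-T(w_i,\xi_i)$, and those in $p_3,q_3$ give $-C(p_3,q_3)$. For $i=1,2$ there remains
\[
-\phi(p_i^2+p_ih_i+h_i^2)-\mu q_i^2-k\eta p_ih_i+v_i(fp_i+\beta zq_i+d_0h_i),
\]
which equals $-B(p_i,q_i,g_i)$ after the substitution $h_i=g_i-p_i$. As $1-s^2=c^2$, we obtain \eqref{master}.
\end{proof}

The forms $B$ and $T$ are non-negative, but $C$ and $D$ are slightly indefinite for some values of $r$. The field $W_1$ and the relations \eqref{links} make up for this.

\begin{lemma}\label{interior}
At every point where $E\ne0$ and $H\ne0$ we have $\di W\le|H|^2$. If equality holds at such a point, then $\nabla(E/|E|)=0$ there.
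\end{lemma}

\begin{proof}
We keep the above normalization. We have $V-H\times E=-y(q+se_1)$, $\di(H\times E)=\eta z-1$, and
\[
y\nabla\ell=\tfrac12z\Phi\,se_1-\chi(q-\eta p),\qquad y\,\partial_ic=s(E_{i2}+\eta\rho_i).
\]
Therefore
\[
\di W_1=\ell c^2(\di V+1-\eta z)-(q+se_1)\cdot\bigl(c^2\,y\nabla\ell+2\ell c\,y\nabla c\bigr).
\]
We use \eqref{links}, \eqref{divV}, \eqref{rho} and the relation $s\rho_1=su+ch_1+cs(1-z)$. This gives $\di W_1=X_1+X_2$, where
\begin{align*}
X_1&=Y_1-s^2(L_1uc+L_0c^2)-2\ell cs^2(\xi_1+w_1)+\ell(\tfrac32-\eta z)c^4\\
&\qquad+c^2s\bigl(L_2q_1-\chi\eta p_1-(2\ell+\sigma z)h_1\bigr),\\
X_2&=Y_2-c^2\bigl((\tfrac32\ell-\chi)q_3^2+\chi\eta p_3q_3\bigr)-cs\bigl(q_2(\ell q_3+\sigma zp_3)-\sigma z\,g_2q_3\bigr),\\
Y_1&=-2\ell c\xi_1(c\xi_1+sq_1)-c^2(2\ell-\chi)q_1(q_1-\eta p_1)-\sigma z\,q_1g_1,\\
Y_2&=-2\ell c\xi_2(c\xi_2-sq_2)-c^2(2\ell-\chi)q_2(q_2-\eta p_2)-\sigma z\,c^2q_2g_2 .
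\end{align*}
In the rest of the proof we use Lemma~\ref{scalar}(i) without further mention.

The three terms of $Y_i$ are at most $\frac12aq_i^2$, $\frac18p_i^2$ and $\frac12(aq_i^2+g_i^2)$, respectively. Consider the form
\[
B_0(p,q,g)=B(p,q,g)-\tfrac14(g-p)^2-\tfrac1{20}p^2-\tfrac14aq^2-(\phi-\tfrac23)g^2 .
\]
Its minimum with respect to $q$ is at least
\[
\bigl(\tfrac7{10}-\tfrac a3\bigr)p^2-\bigl(|\tfrac12-\theta f|+\tfrac23d\bigr)|pg|+\bigl(\tfrac5{12}-\tfrac{d^2}{3a}\bigr)g^2 ,
\]
so $B_0$ is positive definite by Lemma~\ref{scalar}(ii). For $i=1,2$ we obtain
\begin{equation}\label{budget}
B(p_i,q_i,g_i)-\tfrac1{16}Y_i\ge B_0(p_i,q_i,g_i)+\tfrac14h_i^2+\tfrac1{25}p_i^2+\tfrac3{16}aq_i^2+(\phi-\tfrac7{10})g_i^2 .
\end{equation}

We now estimate the other terms of $X_1$. Since $L_2^2\le a$, $\chi\eta\le\frac12$ and $2\ell+\sigma z\le2$, Young's inequality gives
\[
\tfrac1{16}c^2\bigl|L_2q_1-\chi\eta p_1-(2\ell+\sigma z)h_1\bigr|
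\le\tfrac3{16}aq_1^2+\tfrac1{25}p_1^2+\tfrac14h_1^2+\bigl(\tfrac1{192}+\tfrac{25}{4096}+\tfrac1{64}\bigr)c^4 .
\]
The last bracket is less than $0.027$, and $0.027+\frac3{32}\ell\le\frac18-\frac z{25}$. Since $T(w,\xi)\ge k(w+\xi)^2\ge\ell^2(w+\xi)^2$, we also have
\[
\tfrac18\ell\,|c|\,s^2|\xi_1+w_1|\le T(w_1,\xi_1)+\tfrac1{256}s^2c^2 .
\]
Finally $g_1^2\ge c^2u^2$ by \eqref{links}. Together with \eqref{budget}, these estimates yield
\begin{equation}\label{odd}
B(p_1,q_1,g_1)+T(w_1,\xi_1)+D(u,c)-\tfrac1{16}X_1\ge B_0(p_1,q_1,g_1)+s^2\tilde D(u,c)+c^2\hat D(u,c).
\end{equation}

For $X_2$ we use
\begin{align*}
\tfrac1{16}|cq_2(\ell q_3+\sigma zp_3)|&\le\tfrac3{16}aq_2^2+\tfrac1{192}c^2\bigl(\tfrac32q_3^2+12\sigma^2z^2p_3^2\bigr),\\
\tfrac1{16}\sigma z\,|cg_2q_3|&\le(\phi-\tfrac7{10})g_2^2+\tfrac1{600}c^2q_3^2 .
\end{align*}
The terms in $p_3,q_3$ on the right add up to at most $\frac1{100}c^2(z^2p_3^2+q_3^2)$. Moreover $\delta\ge0$, and by \eqref{links}
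\[
T(w_2,\xi_2)+\tfrac14h_2^2\ge\delta(w_2^2+h_2^2)\ge\tfrac\delta4s^2p_3^2 .
\]
Hence
\begin{multline}\label{even}
B(p_2,q_2,g_2)+T(w_2,\xi_2)+C(p_3,q_3)-\tfrac1{16}X_2\\
\ge B_0(p_2,q_2,g_2)+s^2\bigl(C(p_3,q_3)+\tfrac\delta4p_3^2\bigr)+c^2\tilde C(p_3,q_3).
\end{multline}
By \eqref{master}, the left-hand sides of \eqref{odd} and \eqref{even} add up to $1-\di W$. The right-hand sides are non-negative by Lemma~\ref{scalar}(iii) and (iv). This proves the inequality.

Suppose that equality holds. Since $r<j$, all the forms on the right-hand sides are positive definite. Thus $p=q=0$ and $g_1=g_2=u=c=0$. Then $w_1=w_2=0$ and $\di W_1=0$, so \eqref{master} gives $\xi_1=\xi_2=0$. Hence $E_{i1}=E_{i2}=0$ for all $i$, which means that $\nabla n=0$.
\end{proof}

For a mode of a domain in $\K_+$ we define
\[
\mathcal S(E,H)=\|H\|^{-2}\int_\Omega\bigl(|H|^2-\di W\bigr)\,dx ,
\]
computed after the dilation which makes the eigenvalue equal to one.

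\begin{theorem}\label{gaffney}
Let $\Omega\in\K_+$ and let $(E,H)$ be a mode with eigenvalue $\lambda$. Then $\mathcal S(E,H)\ge0$ and
\[
\int_{\partial\Omega}\bigl(|H|^2-|E|^2\bigr)\kappa\,dS\le\frac{2\lambda}{j^2}\bigl(1-\mathcal S(E,H)\bigr)\int_\Omega|H|^2dx .
\]
\end{theorem}

\begin{proof}
For $\lambda=1$, apply the divergence theorem to $W$ and use Lemmas~\ref{boundary} and~\ref{interior}. The general case follows by scaling.
\end{proof}

\section{The Faber--Krahn inequality}

For $\Omega\in\K$ we consider the deficit
\[
\mathcal D(\Omega)=\frac{|\partial\Omega|}{2\pi j^2}-\frac1{\lambda_1(\Omega)} .
\]

\begin{theorem}\label{monotone}
Let $\Omega_t$ be as in Theorem~\ref{flow}. Then $t\mapsto\mathcal D(\Omega_t)$ is continuous, non-increasing and non-negative. For every $t$ and every first mode $(E,H)$ of $\Omega_t$,
\begin{equation}\label{dini}
\limsup_{\epsilon\to0^+}\frac{\mathcal D(\Omega_{t+\epsilon})-\mathcal D(\Omega_t)}\epsilon\le-\frac2{j^2}\,\mathcal S(E,H).
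\end{equation}
\end{theorem}

\begin{proof}
Fix $t$. Choose a smooth family of diffeomorphisms $\Psi_\epsilon:\overline\Omega_t\to\overline\Omega_{t+\epsilon}$ with $\Psi_0=\mathrm{id}$, and let $X=\partial_\epsilon\Psi_\epsilon|_{\epsilon=0}$. Then $X\cdot\nu=-\kappa$ on $\partial\Omega_t$. Applying \eqref{piolaineq} to $\Psi_\epsilon$ and to its inverse shows that $\lambda_1(\Omega_t)$ is continuous in $t$.

The tensor $M=2E\otimes E+2H\otimes H-(|E|^2+|H|^2)I$ has divergence $2\cu E\times E+2\cu H\times H=0$. Hence
\[
\frac d{d\epsilon}\Big|_{\epsilon=0}\|E^{\Psi_\epsilon}\|^2\|H^{\Psi_\epsilon}\|^2
=\int_{\Omega_t}M:\nabla X\,dx=\int_{\partial\Omega_t}\bigl(|H|^2-|E|^2\bigr)\kappa\,dS .
\]
By \eqref{piolaineq} and Theorem~\ref{gaffney} it follows that, as $\epsilon\to0^+$,
\[
\frac1{\lambda_1(\Omega_{t+\epsilon})}\ge\frac1{\lambda_1(\Omega_t)}-\frac{2\epsilon}{j^2}\bigl(1-\mathcal S(E,H)\bigr)+o(\epsilon).
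\]
This does not require the eigenvalue to be simple. Together with \eqref{area} it gives \eqref{dini}, so the continuous function $\mathcal D(\Omega_t)$ is non-increasing. By Theorem~\ref{flow} and \eqref{pw}, it tends to zero as $t\to t_*$.
\end{proof}

To identify the limits of minimizing sequences we need a lemma on thin cavities. A related dimension reduction, for a fixed profile bounded away from zero, is given in \cite{hmps}.

\begin{lemma}\label{thin}
Let $\Omega\in\K_+$ be contained in the slab $\{|x_3|<\epsilon\}$, let $\Sigma$ be its projection onto the plane $\{x_3=0\}$, and let $\lambda=\lambda_1(\Omega)$. Then
\[
\lambda\ge\bigl(1-3\epsilon\sqrt\lambda-\epsilon^2\lambda\bigr)\lambda^D(\Sigma).
\]
\end{lemma}

\begin{proof}
Let $(E,H)$ be a first mode. The field $x_3(E_3E-|E|^2e_3)$ is tangential on $\partial\Omega$. By the divergence theorem and \eqref{unigaff},
\[
\|E_1\|^2+\|E_2\|^2=\int_\Omega x_3\,E\cdot(\nabla E_3-2\partial_3E)\,dx\le3\epsilon\sqrt\lambda .
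\]
For $\bar x\in\Sigma$, let $L(\bar x)$ be the length of the vertical chord over $\bar x$, and let $F(\bar x)$ be the integral of $E_3$ along this chord. Put $\varphi=F/\sqrt L$. The Poincar\'e inequality on the chords and \eqref{unigaff} give
\[
\|\varphi\|^2\ge\|E_3\|^2-\epsilon^2\lambda\ge1-3\epsilon\sqrt\lambda-\epsilon^2\lambda .
\]
Since $E\in H_0(\cu,\Omega)$, we have $\partial_iF=\int(\partial_iE_3-\partial_3E_i)\,dx_3$ for $i=1,2$. Hence $\int_\Sigma|\nabla F|^2/L\le\lambda$. Now
\[
\frac{|\nabla F|^2}L=|\nabla\varphi|^2+\Bigl(\frac{3|\nabla L|^2}{4L^2}-\frac{\Delta L}{2L}\Bigr)\varphi^2
+\frac12\di\Bigl(\varphi^2\frac{\nabla L}L\Bigr),
\]
and the middle term is non-negative because $L$ is concave.

As $\Omega\in\K_+$, near $\partial\Sigma$ the function $L^2$ is comparable to the distance from $\partial\Sigma$, and $|\nabla L|=O(1/L)$. Each chord lies within distance $O(L)$ of the curve in $\partial\Omega$ where $\nu_3=0$, and $E_3$ vanishes on this curve. So $F=O(L^2)$. Consequently the divergence term integrates to zero, and $\varphi\in H^1_0(\Sigma)$ with $\|\nabla\varphi\|^2\le\lambda$. The claim follows.
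\end{proof}

We are now ready for the main result.

\begin{theorem}\label{principal}
Every bounded convex domain $\Omega\subset\R^3$ satisfies
\[
\lambda_1(\Omega)\,|\partial\Omega|>2\pi j^2 ,
\]
and the constant is optimal. If $\Omega_i\in\K$, $|\partial\Omega_i|=2\pi$ and $\lambda_1(\Omega_i)\to j^2$, then after rigid motions $\Omega_i$ converges to a flat disc of radius one.
\end{theorem}

\begin{proof}
By Theorem~\ref{monotone}, $\mathcal D\ge0$ on $\K_+$. By density and Lemma~\ref{piola}, $\mathcal D\ge0$ on $\K$. The field $J_0(j|\bar x|)e_3$ solves \eqref{main} with $\lambda=j^2$ in the cylinder $\{|\bar x|<1,\ |x_3|<\epsilon\}$, whose surface area tends to $2\pi$ as $\epsilon\to0$. So the constant cannot be increased.

We claim that \emph{no sequence $\Omega_i\in\K$ with $\mathcal D(\Omega_i)\to0$ converges to a set $\Omega\in\K$.} Applied to a constant sequence, the claim gives the strict inequality.

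Suppose that such a sequence exists. By approximation and scaling we may assume that $\Omega_i\in\K_+$ and $|\partial\Omega|=2\pi j^2$. Let $\epsilon_i=\mathcal D(\Omega_i)^{1/2}+1/i$, and run the flow starting from $\Omega_i$. By \eqref{area} it exists up to time $\epsilon_i$ when $i$ is large. The deficit is initially less than $\epsilon_i^2$ and stays non-negative. By \eqref{dini}, at some time in $[0,\epsilon_i]$ there is therefore a first mode with $\mathcal S\le j^2\epsilon_i$.

The domain at that time is contained in $\Omega_i$, has no larger deficit, and has lost at most $4\pi\epsilon_i$ of surface area. By the strict monotonicity of the surface area, these domains also converge to $\Omega$. Their first eigenvalues tend to $1$. After dilations with ratios tending to one, and a change of notation, we thus have $\Omega_i\in\K_+$ and first modes $(E^i,H^i)$ such that
\[
\Omega_i\to\Omega,\qquad \lambda_1(\Omega_i)=1,\qquad \mathcal S(E^i,H^i)\to0 .
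\]

By interior elliptic estimates, a subsequence of $(E^i,H^i)$ converges in $C^\infty_{\rm loc}(\Omega)$ to a pair $(E,H)$. The domains $\Omega_i$ are uniformly bi-Lipschitz images of $\Omega$. So \eqref{unigaff} and the Sobolev inequality bound $E^i$ in $L^6(\Omega_i)^3$, and this implies $\|E\|=1$. The extensions by zero of $E^i$ are bounded in $H(\cu,\R^3)$, hence $E\in H_0(\cu,\Omega)$, as in \cite{lz2}. Therefore $(E,H)$ is a mode of $\Omega$ with eigenvalue $1$.

By Fatou's lemma, $\di W=|H|^2$ for this mode wherever $E\ne0$ and $H\ne0$. By Lemma~\ref{interior} and analyticity, $E$ is everywhere parallel to a fixed vector, say $e_3$. As $\di E=0$, we have $E=\varphi(\bar x)e_3$, where $\varphi\not\equiv0$ is analytic and $-\Delta\varphi=\varphi$. The extension by zero of $E$ has square integrable curl. Hence $\varphi\in H^1_0(\Sigma)$ for almost every non-empty horizontal section $\Sigma$ of $\Omega$. For such a section $\lambda^D(\Sigma)\le1$, and so $2|\Sigma|\ge2\pi j^2=|\partial\Omega|$. This is impossible, and the claim is proved.

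Finally let $|\partial\Omega_i|=2\pi$ and $\lambda_1(\Omega_i)\to j^2$. Again we may assume that $\Omega_i\in\K_+$. If the minimal widths were bounded below along a subsequence, then the diameters would be bounded along it, and the Blaschke selection theorem would contradict the claim. So after rigid motions $\Omega_i\subset\{|x_3|<\epsilon_i\}$ for some $\epsilon_i\to0$.

The projections $\Sigma_i$ satisfy $|\Sigma_i|\le\pi$, and $\limsup\lambda^D(\Sigma_i)\le j^2$ by Lemma~\ref{thin}. By comparison with strips their widths are bounded below, so their diameters are bounded. After translations, any limit $\Sigma$ of a subsequence satisfies $|\Sigma|\le\pi$ and $\lambda^D(\Sigma)\le j^2$. It is therefore a disc of radius one.
\end{proof}

\section{Estimates for the auxiliary functions}

In this section we prove Lemma~\ref{scalar}. Besides \eqref{ode}, we use the recurrence relations and the expansion $J_{\alpha+1}(r)/J_\alpha(r)=\sum_i2r/(j_{\alpha,i}^2-r^2)$, see \cite{watson}. They give
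\begin{equation}\label{zeta}
\sigma=\frac{J_2}{rJ_1}=\frac14+\zeta\,(2-z),\qquad \zeta=\frac{J_3}{4rJ_2},
\end{equation}
and they show that $\sigma$ and $\zeta$ increase with $r$. We have $\zeta\to1/24$ as $r\to0$, and $\sigma=2/j^2$ at $r=j$. Moreover $z=1$ exactly at the first positive zero $r=1.84118\ldots$ of $J_1'$, where $\sigma=1/r^2$. Since $j^2=5.78318\ldots$, we obtain $\beta=0.128482\ldots$ and
\begin{equation}\label{zetabounds}
0.0449\le\zeta\le0.048\quad\text{if }z\le1,\qquad\quad \tfrac1{24}\le\zeta\le0.045\quad\text{if }z\ge1 .
\end{equation}
The following identities are consequences of the definitions:
\begin{equation}\label{ids}
\begin{gathered}
\theta=\frac z{r^2-z+z^2},\qquad \omega=1+\theta(1-z),\qquad \chi=\tfrac12z(1-\theta),\qquad \chi\eta=\tfrac12z\Phi\theta,\\
a=2\beta+\beta r^2(1-\theta),\qquad k=(2-z)(1-\beta-\beta/\sigma),\\
\phi=1+z\bigl((1-2\beta)\sigma-2\beta\bigr),\qquad f=1-2\beta z+\Phi(1-k-\beta z),\\
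d=z\omega\bigl(1-4\beta+(1-\beta)\sigma(1-z)\bigr),\qquad L_2=\ell-\tfrac12z(1-z)(2\sigma-\Phi\theta).
\end{gathered}
\end{equation}
In the polynomial bounds below, all decimal coefficients are exact numbers.

\subsection{Bounds on the whole range}

By \eqref{zeta} and \eqref{zetabounds} we have $\frac14\le\sigma\le2/j^2$, $\sigma z\le\frac12$, $2\sigma\le\Phi$ and $z\Phi\le1$. In particular $m>0$ and $0\le\theta\le1$. From \eqref{ids} we get
\[
0.7\,\ell\le k\le\ell\le\Phi,\qquad 0.85\le\phi\le1,\qquad 2\beta\le a\le\mu\le1,\qquad d\ge0 .
\]
Thus $D_1,L_1\ge0$ and $\beta z^2\theta\le4\beta\le2a$.

The inequality $\Phi\theta\le2\sigma$ is equivalent to $(3z-4)\Phi\le2\sigma z$. This is obvious for $z\le4/3$. For larger $z$ it follows from $\sigma\ge\frac14$ and $(2-z)(8-3z)\ge0$. Since $\eta(2\ell-\chi)=\frac12z(2\sigma-\Phi\theta)$, we obtain $\chi\le2\ell$ and
\[
\eta^2(2\ell-\chi)\le\tfrac12z\eta\,\Phi(1-\theta)=\tfrac12z\Phi^2\theta\le\tfrac12 .
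\]
We also obtain $0\le L_2\le\ell$ for $z\le1$, and $0\le L_2\le\ell+\frac12(z-1)=\frac12$ for $z\ge1$. To complete the proof of (i), it remains to show that $\ell^2\le k$ and $\ell\le a$.

\subsection{The range $0\le z\le1$}

Here $0.3398-0.0449z\le\sigma\le0.346-0.048z$, and hence $0.3398\le\sigma/\Phi\le0.346+0.08z$. By \eqref{ode}, the derivative of $r^2$ with respect to $z$ is $-2/\Phi=-2-2z\sigma/\Phi$. Integrating, we get
\[
r^2=j^2-2z-2\psi z^2,\qquad 0.169\le\psi\le0.2 .
\]
Therefore
\begin{gather*}
\mu=1-2\beta z-2\beta\psi z^2,\qquad k=1-(1-3\beta)z+2\beta\psi z^2,\\
\theta=\frac z{j^2-3z+(1-2\psi)z^2},\qquad f=1+(1-6\beta)z-z^2\bigl((1-4\beta)\sigma+2\beta\psi\Phi\bigr).
\end{gather*}
Inserting the bounds for $\sigma$ and $\psi$ in these formulas and in \eqref{ids}, we find in turn
\begin{gather*}
z(0.17+0.1z)\le\theta\le z(0.173+0.125z),\qquad 1\le\omega\le1.06,\\
1+0.22z(1-z)\le f\le1+0.23z-0.208z^2+0.037z^3\le1.08,\\
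1-0.47z\le a\le1-0.38z,\qquad \mu\ge1-0.31z,\qquad k\ge1-0.615z,\\
\phi\ge1-0.005z-0.034z^2,\qquad d\le z(0.84-0.32z),\\
\chi\le0.5z-0.085z^2,\qquad \chi\eta\ge0.085z^2 .
\end{gather*}
In particular $\ell^2\le k$ and $\ell\le a$. For the coefficients of the quadratic forms we then get
\begin{align*}
C_2&\ge0.75+0.25z+0.092z^2-0.038z^3,& D_2&\ge0.75+0.08z-0.045z^2,\\
C_1&\le1.5+0.096z-0.212z^2-0.14z^3,& D_1&\le1.5-0.19z-0.23z^2,\\
C_0&\ge0.75-0.322z-0.062z^2+0.022z^4,& L_0&\ge2-1.21z+0.21z^2,\\
D_0&\le0.25+0.436z-0.068z^2-0.048z^3,& L_1&\le1-0.15z .
\end{align*}
Here $C_1$ was estimated in the form $f+\theta(1-z)f-\beta z\theta+k/2$, and $\phi\le1$ was used for $D_1$. We also have $C_1\ge1.5-0.35z\ge2C_0$.

\medskip\noindent\emph{Proof of} (ii). We have $\theta f<\frac12$ and $\frac12-\theta f+\frac23d\le0.5+0.39z-0.313z^2\le0.63$. Moreover $d^2\le0.275z$ and $a\ge0.53$. So the right-hand side of (ii) is at least $4(0.366+0.126z)(0.416-0.173z)\ge0.47>0.63^2$.

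\medskip\noindent\emph{Proof of} (iii). Multiplying out the bounds above gives
\[
4C_0(C_2+\tfrac1{16})-C_1^2\ge0.187-0.585z+0.379z^2+0.166z^3 .
\]
The right-hand side is positive. Indeed,
\begin{equation}\label{cubic}
z^3\ge1.2z^2-0.36z ,
\end{equation}
and after this substitution we are left with a quadratic of negative discriminant.

It remains to treat the case $\delta=\Phi-k^2/\mu$, in which the form degenerates at $z=0$. The required discriminant inequality can be written as
\begin{equation}\label{ess}
(C_1-2C_0)^2\le4C_0\Bigl(A-\frac{(\mu-k)^2}{4\mu}\Bigr),\qquad A=C_2-C_1+C_0+\tfrac14(\Phi+\mu-2k).
\end{equation}
Using $\omega-\theta=1-z\theta$ and $\sigma(1-\mu)=(1-2\beta)\sigma-2\beta+\beta z$, we find the exact formula
\[
A=\phi+\mu-k-(1-z\theta)(f+\beta z)=z^2\bigl((1-2\beta)\sigma-\beta-2\beta\psi\bigr)+z\theta(f+\beta z).
\]
Hence $A\ge z^2(0.242+0.088z)$. Next, $0\le\mu-k\le0.3576z(1-0.24z)$ and $(1-0.24z)^2\le\mu$. So $(\mu-k)^2/(4\mu)\le0.032z^2$. The right-hand side of \eqref{ess} therefore exceeds the left-hand side by at least
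\[
z^2\bigl(4(0.75-0.384z)(0.21+0.088z)-0.74(0.74-0.088z-0.14z^2)\bigr)\ge0.05z^2 .
\]

\medskip\noindent\emph{Proof of} (iv). In $\tilde C$, the coefficient of $p^2$ is at least $0.75+0.25z+0.082z^2-0.038z^3$, and that of $q^2$ is at least $0.833-0.4z-0.057z^2+0.022z^4$. The mixed coefficient has modulus at most $1.5+0.096z-0.217z^2-0.14z^3$. In $\tilde D$, the coefficient of $c^2$ is at least $0.871-0.512z+0.081z^2+0.048z^3$, and the mixed coefficient is at most $1.5625-0.199z-0.23z^2$. In $\hat D$, the diagonal coefficients are at least $1.04$ and $0.625-0.396z+0.068z^2+0.048z^3$.

For each form, four times the product of the diagonal coefficients minus the square of the mixed coefficient is thus bounded below as follows:
\begin{align*}
\tilde C:&\quad 0.249-0.655z+0.344z^2+0.146z^3,\\
\tilde D:&\quad 0.171-0.636z+0.601z^2,\\
\hat D:&\quad 0.35-1.08z+0.93z^2 .
\end{align*}
After applying \eqref{cubic} to the first polynomial, we have three quadratics with negative discriminant. So all three are positive.

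\medskip\noindent\emph{Proof of} (v). We have $r^2\phi=r^2-z(2-z)+2zk\ge j^2-2z-0.63z^2$. Also $\sqrt{\mu\phi}\ge1-0.2z$ and $(j^2+2\mu)y^2\ge1.2z^2$. So the left-hand side of (v) exceeds the right-hand side by at least $0.17z^2$.

\subsection{The range $1\le z<2$}

Put $x=z-1$. Since $r^2=(1-x)/\sigma$, formulas \eqref{zeta} and \eqref{zetabounds} give
\begin{gather*}
(1-x)(3.389+0.517x)\le r^2\le(1-x)(3.43+0.57x),\\
0.705-0.25x+0.045x^2\le\Phi\le0.709-0.209x .
\end{gather*}
By \eqref{ids} and the identity $1-k-\beta z=(1-2\beta)x+\beta r^2$, we find in turn
\begin{gather*}
0.29+0.45x\le\theta\le0.3+0.7x,\qquad \omega\le1-0.29x-0.45x^2,\\
0.85\le f\le1.06-0.08x,\qquad k\le0.436(1-x),\qquad \phi\ge0.959-0.103x,\\
0.256+0.3(1-x)^2\le a\le\mu\le0.698-0.367x,\\
d\le0.487+0.13x-0.47x^2\le0.5,\qquad \chi\le0.355+0.13x .
\end{gather*}
In particular $\ell\le a$. Also $\ell^2\le\frac12\ell\le k$, and the proof of (i) is complete. Using $C_0=\frac32\beta+\beta r^2(\frac34-\theta)$ and $0.435\le\beta/\sigma\le0.514$, we further get
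\begin{gather*}
D_2\ge0.78-0.05x,\qquad D_1\le1.08-0.53x,\qquad D_0\le0.57+0.211x,\\
C_2\ge1.026+0.33x,\qquad C_0\ge0.38-0.49x+0.3x^2,\qquad L_0\ge0.5,\qquad L_1\le0.8,\\
-0.29\le C_1-\tfrac1{16}\chi\eta\le C_1\le P:=1.242-0.62x-0.47x^2 .
\end{gather*}

\medskip\noindent\emph{Proof of} (ii). The bounds for $\theta$, $f$ and $d$ give $|\frac12-\theta f|+\frac23d\le0.59$. Those for $d$ and $a$ give $d^2\le\frac12d\le\frac23a$. So the right-hand side of (ii) is at least $4\cdot\frac7{15}\cdot\frac7{36}>0.36>0.59^2$.

\medskip\noindent\emph{Proof of} (iii) \emph{and} (iv). The diagonal coefficients of $\tilde C$ are at least $1.01+0.3x$ and $0.394-0.545x+0.3x^2\ge0.14$. We have
\begin{align*}
4(1.026+0.33x)(0.38-0.49x+0.3x^2)-P^2&\ge0.016,\\
4(1.01+0.3x)(0.394-0.545x+0.3x^2)-P^2&\ge0.049-0.19x+0.89x^2>0 .
\end{align*}
Both products also exceed $0.29^2$. Hence $C$ and $\tilde C$ are positive definite, and (iii) follows because $\delta\ge0$. For $\tilde D$ and $\hat D$, respectively, it suffices to note that
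\begin{align*}
(1.13-0.53x)^2&<4\cdot0.73\,(0.457-0.211x),\\
(1.08-0.53x)^2&<4\cdot0.88\,(0.345-0.171x).
\end{align*}
By convexity, these two inequalities need only be checked at $x=0$ and $x=1$.

\medskip\noindent\emph{Proof of} (v). We have $z\sqrt\phi\ge0.97$ and $\mu>\frac14$. By the inequality of arithmetic and geometric means,
\[
r^2\phi+(j^2+2\mu)y^2+2z\sqrt{\mu\phi}\ge2z\sqrt\phi\,\bigl(\sqrt{j^2+2\mu}+\sqrt\mu\bigr)\ge5.82>j^2 .
\]
This completes the proof of Lemma~\ref{scalar}. \qed

\end{document}
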